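\documentclass[12pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Rare Collisions and Markov Limits in Weakly Chaotic Systems of Hard Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the energies of small hard balls moving in ergodic dispersing or semi-dispersing tables converge, as the diameter tends to zero, to the Markov jump process of Gaspard and Gilbert. The number of balls, the dimension and the interaction graph are arbitrary, and no rate of mixing is assumed. Applications to a gas in a container and to a heat conducting chain are given.
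\end{abstract}

\tableofcontents

\section{Introduction}

The ergodic theorem gives the frequency with which an orbit visits a set $H$. If the dynamics is chaotic and $H$ is small, one expects more: on the time scale $1/\mu(H)$ the visits should form a Poisson process. For billiards the natural sets $H$ are small pieces of the boundary. Bunimovich and Su proved the Poisson law for such holes in planar billiards \cite{BS1}. In \cite{BS2} they used maximal large deviations to obtain convergence rates under arbitrarily slow polynomial mixing (see \cite{AMM,BS3} for later work). These results rest on Young towers, and the hole is passive: one records the visits of an orbit which the hole does not affect.

The rare events of kinetic theory are not passive. Let $N$ hard balls of diameter $\epsilon$ move in a chaotic container in dimension $d$. This is a billiard in dimension $dN$, and a collision of two balls is a visit to a piece of its boundary of size $\epsilon^{d-1}$. Each visit changes the energies, and with them the dynamics that leads to the next visit. The system is weakly chaotic, because the $N$ energies are conserved for times of order $\epsilon^{1-d}$. On this time scale they are expected to follow a Markov jump process. This is called the \textbf{rare interaction limit}.

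Processes of this kind were postulated by Kac \cite{Kac} as a basis for kinetic theory. Gaspard and Gilbert \cite{GG1,GG2} proposed to derive Fourier's law for the confined hard balls of \cite{BLPS} in two steps: first the rare interaction limit, then a hydrodynamic limit for the jump process. The jump process has since been studied in its own right \cite{GKS,Sasada}. For the first step there are heuristic and numerical derivations \cite{GG1,BGNST} and preparatory estimates \cite{BNST}. The closest theorem is due to Dolgopyat and N\'andori \cite{DN}, who found the limit law of the \emph{first} collision time of \emph{two} small discs in a planar Sinai billiard. As far as we know, convergence to the jump process has not been proved for any system of hard balls.

Our main result (Theorem \ref{main}) establishes the rare interaction limit for small balls. It goes beyond the earlier work in three ways.
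\begin{enumerate}
\item The theorem of \cite{DN} concerns one collision of two discs. Theorem \ref{main} describes the whole sequence of collisions, for any number of balls in any dimension.
\item The limit is the process of \cite{GG1,GG2}. Corollaries \ref{gas} and \ref{chain} derive it from Newtonian dynamics, for all macroscopic times and from any absolutely continuous initial distribution.
\item The papers \cite{BS2,BNST,DN} use quantitative mixing. We need only ergodicity of the motion of a single ball. Infinite horizon is allowed, and so are the slowly mixing semi-dispersing tables of \cite{BS2} with smooth scatterers.
\end{enumerate}

The proof has three steps. We first show that, just before a near collision, one ball can be moved along its wave front by a distance $\delta$ independent of $\epsilon$, while the remote past of the whole gas stays almost unchanged. Thus a collision is at least as likely, given the past, as a near miss at distance $\delta$ predicts. Next, for fixed $\delta$, near misses are counted by the ergodic theorem. Finally, the mean number of collisions is known exactly, which turns the lower bound into an equality. We never have to follow the singular measures produced by a collision.

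Several ingredients are classical. The curvature operators of wave fronts come from Sinai and Chernov \cite{Sinai,SC}, and the convexity we use is the infinitesimal form of that in \cite{BFK}. Limit laws for rare events were obtained from conditional probabilities in \cite{DR}. Martingale problems were used for deterministic particle systems in \cite{CD,DL}.

Section \ref{defs} contains the definitions, and the theorems are stated in section \ref{results}. Section \ref{fronts} studies wave fronts of the interacting system. The proofs are completed in section \ref{proofs}, and applications are given in section \ref{apps}.

\section{Definitions and Notations}\label{defs}

The following conventions are used below.
\begin{enumerate}
\item We fix $d\ge2$, $N\ge2$, a flat torus $\mathbb T^d$, and a graph $G$ on $\{1,\dots,N\}$. An edge is written $kl\in G$.
\item ``$a\precsim b$'' means $a\le Cb$, where $C$ does not depend on the orbit or on the parameters $\epsilon,\delta,T$. It may depend on the parameters $\kappa,\kappa'$ of section \ref{fronts}.
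\item $|Q|$ is the volume of $Q$. On $S^{d-1}$, $dn$ is the surface measure and $\sigma$ is the uniform probability. $\mathbb B_r$ is the open ball of radius $r$ about $0$ in $\RR^{d-1}$.
\end{enumerate}

\begin{definition}[Tables]
A table is a set $Q=Q^0\setminus\bigcup_pO_p$, where $Q^0$ is $\mathbb T^d$ or a rectangular box in $\mathbb T^d$. The scatterers $O_p$ are open convex bodies, finite in number and at least one. Their closures are disjoint from each other and from $\partial Q^0$. Their boundaries are $C^3$, with positive definite second fundamental forms. The walls of $Q$ are the sets $\partial O_p$ and the faces of $Q^0$.
\end{definition}

We fix tables $Q_1,\dots,Q_N$, which may coincide.

\begin{assumption}\label{erg}
The billiard flow with unit speed in each $Q_k$ is ergodic.
\end{assumption}

This holds for every table if $d=2$ \cite{Sinai}. For $d\ge3$ it holds if the scatterers are algebraic, for instance balls \cite{SC,BCST}. A box is reduced to a torus by reflections in its faces.

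\begin{definition}[The gas]
A state is $x=(q,v)$ with $v\in\RR^{dN}$ and
\[
q\in\mathbf Q_\epsilon:=\Big\{q\in\prod_kQ_k:\ |q_k-q_l|\ge\epsilon\text{ for all }kl\in G\Big\}.
\]
The point $q_k$ moves with velocity $v_k$ and is reflected by the walls of $Q_k$. If $kl\in G$, $q_l-q_k=\epsilon n$ with $|n|=1$, and $w:=v_k-v_l$ satisfies $w\cdot n>0$, then a binary collision occurs:
\begin{equation}\label{rule}
v_k'=v_k-(w\cdot n)n,\qquad v_l'=v_l+(w\cdot n)n .
\end{equation}
The orbit is denoted by $x(t)$. The equilibrium measure $\PP_\epsilon$ is the probability proportional to $\one_{\mathbf Q_\epsilon}(q)e^{-|v|^2/2}dq\,dv$. We write $\PP_0$ for this measure on $\prod Q_k\times\RR^{dN}$, and call the dynamics without binary collisions the free flow.
\end{definition}

The gas is a billiard, so its flow is defined almost everywhere and preserves $\PP_\epsilon$ \cite[Chapter 6]{CFS}. Clearly $\PP_\epsilon\to\PP_0$ in total variation. Put
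\[
s^\epsilon(t):=\big(|v_1|,\dots,|v_N|\big)(\epsilon^{1-d}t),
\]
and let $\mathcal N^\epsilon(t)$ be the number of binary collisions up to time $\epsilon^{1-d}t$.

\begin{definition}[The energy exchange process]
For $kl\in G$ put $c_{kl}:=|Q_k\cap Q_l|/(|Q_k||Q_l|)$. For a function $h(v,n)$ and $s\in[0,\infty)^N$ define
\[
\bar h_{kl}(s):=c_{kl}\iint\big((v_k-v_l)\cdot n\big)_+\,h(v,n)\,dn\,d\sigma^N(e),\qquad v=(s_1e_1,\dots,s_Ne_N).
\]
The energy exchange process $s(t)$ is the Markov jump process with generator
\begin{equation}\label{gen}
\mathcal L\phi(s):=\sum_{kl\in G}c_{kl}\iint\big((v_k-v_l)\cdot n\big)_+\big[\phi(s')-\phi(s)\big]\,dn\,d\sigma^N(e),
\end{equation}
where $s'$ is the vector of speeds after the collision (\ref{rule}). Let $\mathcal N(t)$ be the number of its jumps up to time $t$.
\end{definition}

The jumps preserve $|s|$ and the total rate is $O(|s|)$, so this process is well defined.

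\section{A Theorem on Rare Collisions}\label{results}

\begin{theorem}[Rare interaction limit]\label{main}
Suppose that Assumption \ref{erg} holds. Let $\varrho$ be any probability density with respect to $\PP_0$, and let the law of $x(0)$ be proportional to $\varrho\,\PP_\epsilon$. Then, as $\epsilon\to0$,
\[
(s^\epsilon,\mathcal N^\epsilon)\Longrightarrow(s,\mathcal N)
\]
in the Skorokhod space of paths on $[0,\infty)$. Here $s(0)$ has the law of $(|v_1|,\dots,|v_N|)$ under $\varrho\,\PP_0$.
\end{theorem}

The first jump time of $s$ is exponential given $s(0)$, so we obtain the following extension of the main result of \cite{DN}.

\begin{corollary}[The first collision]
Under the same conditions, let $\tau_\epsilon$ be the time of the first binary collision. Then for every $t>0$ the probability that $\epsilon^{d-1}\tau_\epsilon>t$ tends to
\[
\EE\exp\Big(-t\,|\mathbb B_1|\sum_{kl\in G}c_{kl}\iint|s_k(0)e-s_l(0)e'|\,d\sigma(e)d\sigma(e')\Big).
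\]
\end{corollary}

Theorem \ref{main} will be deduced from a form of Boltzmann's hypothesis of molecular chaos. It says that, whatever happened before, collisions occur at the rate computed from independent uniform positions and directions.

\begin{theorem}[Molecular chaos]\label{chaos}
Suppose that Assumption \ref{erg} holds. Fix $ij\in G$, a bounded continuous function $h(v,n)$, and times $0=r_0\le\dots\le r_\ell\le t'<t''$. Let $\psi$ be a bounded Lipschitz function of $\ell+1$ states, and put
\[
\Psi:=\psi\big(x(\epsilon^{1-d}r_0),\dots,x(\epsilon^{1-d}r_\ell)\big).
\]
Let $H_\epsilon$ be the sum of $h(v,n)$ over the collisions of $i$ and $j$ in the time interval $\epsilon^{1-d}[t',t'']$, where $v$ is taken just before the collision. Then
\[
\lim_{\epsilon\to0}\EE_\epsilon\Big[\Psi\cdot\Big(H_\epsilon-\int_{t'}^{t''}\bar h_{ij}(s^\epsilon(t))\,dt\Big)\Big]=0 .
\]
\end{theorem}

\begin{remark}
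The regime here differs from the Boltzmann--Grad limit \cite{Lanford,DHM}, in which $N\epsilon^{d-1}$ is fixed and a ball typically meets a new partner at each collision. For us $N$ is fixed, and the same balls collide again and again. The limit also differs from the weak coupling limit of \cite{DL}, where a small smooth interaction leads to a diffusion.
\end{remark}

\section{Wave Fronts with a Long Past}\label{fronts}

In this section the present time is $0$, and we study the orbit on an interval $[-T,0]$. An edge $ij\in G$ is fixed.

\subsection{Jacobi fields and leaves}

The set $\mathbf Q_\epsilon$ is defined by constraints $f_a(q)\ge0$. Here $f_a=\dist(q_k,W)$ for a wall $W$ of $Q_k$, or $f_a=|q_k-q_l|-\epsilon$ for an edge $kl$. Each $f_a$ is convex near its zero set. We write $\dot f_a:=\nabla f_a\cdot v$. The word ``collision'' now refers to any constraint.

An orbit segment is \emph{regular} if it has finitely many collisions, none of them is tangential or occurs at an endpoint, and simultaneous collisions involve disjoint sets of balls. Such simultaneous collisions commute, so the flow is $C^2$ near a regular segment. Almost every segment is regular.

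A Jacobi field $J(t)\in\RR^{dN}$ is the derivative of $q(t)$ along a family of orbits. Between collisions $\ddot J=0$. Differentiating the law of reflection gives (see \cite{SC})
\begin{equation}\label{jacobi}
J^+=RJ^-,\qquad\dot J^+=R(\dot J^-+\mathcal KJ^-),\qquad\mathcal K:=2|v\cdot\nu|\,V^*KV\ge0 .
\end{equation}
Here $\nu$ is the unit normal to the boundary, $R$ is the reflection in $\nu^\perp$, $V$ is the projection onto $\nu^\perp$ along the incoming velocity $v$, and $K\ge0$ is the second fundamental form. Since $R$ is orthogonal and $\mathcal Kv=0$, we have two consequences.
\begin{enumerate}[(J1)]
\item $|J(t)|$ is a convex function of $t$. At a collision its derivative increases by $\langle J^-,\mathcal KJ^-\rangle/|J|$.
\item $v(t)\cdot J(t)$ is an affine function of $t$. Its slope is the derivative of $|v|^2/2$ along the family.
\end{enumerate}
The same statements hold for a single ball in its table.

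Fields with $J(-T)=0$ have the form $J(t)=M(t)\dot J(-T)$. By (J1) the matrix $M(t)$ is invertible for $t>-T$. Put $B(t):=\dot M(t)M(t)^{-1}$ and $D:=|\det M(0)|$. Let $t_1\le\dots\le t_{\bar m}$ be the collision times, $t_0:=-T$, $t_{\bar m+1}:=0$, and $\Delta_m:=t_{m+1}-t_m$. With $B_m^\pm:=B(t_m\pm0)$, formula (\ref{jacobi}) gives
\begin{equation}\label{riccati}
\begin{gathered}
B_1^-=\Delta_0^{-1}I,\qquad B_m^+=R_m(B_m^-+\mathcal K_m)R_m,\qquad B_{m+1}^-=B_m^+(I+\Delta_mB_m^+)^{-1},\\
D=\Delta_0^{dN}\prod_{m=1}^{\bar m}\det(I+\Delta_mB_m^+).
\end{gathered}
\end{equation}
Simultaneous collisions may be listed in either order. As they commute, (\ref{riccati}) then remains valid for nearby orbits with the same listing.

The matrices $B(t)$ are symmetric and nonnegative. The map $y\mapsto y/(1+\Delta y)$ is increasing, $1$-Lipschitz and bounded by $1/\Delta$ on $[0,\infty)$. By induction over the collisions we get, for $-T\le t'<t$,
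\begin{equation}\label{Bbound}
\|B(t)\|\le\frac1{t-t'}+\sum_{t'\le t_m\le t}\|\mathcal K_m\| .
\end{equation}

Let $\mathcal U$ be the open set of states $x=x(0)$ with $v_i(0)\ne0$ whose orbit on $[-T,0]$ is regular. The level sets in $\mathcal U$ of
\[
\Pi(x):=\big(q(-T),\ (q_k(0))_{k\ne i},\ |v|^2/2\big)
\]
will be called \emph{leaves}. For $\zeta\in\RR^d$, let $\hat\zeta\in\RR^{dN}$ have $i$-th component $\zeta$ and all other components zero.

\begin{lemma}\label{leaves}
The leaves are $(d-1)$-dimensional manifolds, immersed in $Q_i$ by $x\mapsto q_i(0)$. Their tangent vectors are $(\hat\zeta,B(0)\hat\zeta)$ with $\zeta\perp v_i(0)$. They correspond to the Jacobi fields with $J(-T)=0$ and $J(0)=\hat\zeta$. Moreover $\PP_\epsilon=\int\mu_c\,dc$, where $\mu_c$ is a measure on $\Pi^{-1}(c)$ whose density with respect to the area in $Q_i$ is a constant multiple of $|v_i(0)|^{-1}D^{-1}$.
\end{lemma}
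\begin{proof}
Since $M(0)$ is invertible, $(q(-T),q(0))$ are local coordinates on $\mathcal U$. In these coordinates $\PP_\epsilon$ has density proportional to $e^{-|v|^2/2}/D$. By (J2), the gradient of $|v|^2/2$ in the variable $q_i(0)$ equals $v_i(0)/T$. The lemma follows from the coarea formula.
\end{proof}

\subsection{Near collisions and good orbits}

When $q_i$ and $q_j$ are close, put $z:=q_j-q_i\in\RR^d$ and $w:=v_i-v_j$. Fix a unit vector $e_*$. Choose linear isometries $O(w):\RR^{d-1}\to w^\perp$ which depend smoothly on $w/|w|\ne e_*$. Define $t_*\in\RR$ and $b\in\RR^{d-1}$ by
\begin{equation}\label{coords}
z=t_*w+O(w)b,\qquad\text{so that }dz=|w|\,dt_*\,db .
\end{equation}
Thus $t_*$ is the time of closest approach in straight motion, and $b$ is the impact parameter.

For small $\kappa>0$, let $\mathcal X_\kappa$ be the compact set of states such that
\begin{gather*}
\kappa\le|v_k|\le\kappa^{-1}\ \text{ and }\ \dist(q_k,\partial Q_k)\ge\kappa\quad\text{for all }k,\\
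|q_k-q_l|\ge\kappa\quad\text{for all pairs }\{k,l\}\ne\{i,j\},\\
|v_i\cdot w|\ge\kappa,\qquad\big|w/|w|-e_*\big|\ge\kappa .
\end{gather*}
Suppose that $x\in\mathcal X_{\kappa/2}$, $|z|\le4\tau/\kappa$ and $\|B\|\le10\kappa^{-2}$. The derivative of $b=O(w)^*z$ in the direction $(\hat\zeta,B\hat\zeta)$ is $-O(w)^*\zeta$, up to an error of size at most $C(\kappa)\tau|\zeta|$. For $\zeta\perp v_i$ we have $|O(w)^*\zeta|\ge|\zeta||v_i\cdot w|/(|v_i||w|)$. So we can fix $\tau=\tau(\kappa)\le\kappa^2/100$ such that, under these conditions,
\begin{equation}\label{transv}
|\zeta|\precsim\big|db(\hat\zeta,B\hat\zeta)\big|\qquad\text{for all }\zeta\perp v_i .
\end{equation}
The set of near collisions is
\[
\mathcal T_\delta:=\{x\in\mathcal X_\kappa:\ \tau/3\le t_*\le2\tau/3,\ |b|<\delta\}.
\]

A state is \emph{$\eta$-singular} if $f_a\le\eta$ and $|\dot f_a|\le\eta$ for some $a$, or if $f_a\le\eta$ and $f_{a'}\le\eta$ for some $a\ne a'$. For a single ball we use the same definition with its wall constraints only.

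\begin{lemma}\label{sing}
Restrict to states with $|v|$ bounded by a fixed constant, and consider a time interval of length one.
\begin{enumerate}
\item For $\eta\le\epsilon$, the $\PP_\epsilon$-probability that the gas passes through an $\eta$-singular state is $\precsim\eta/\epsilon$.
\item For small $\eta$, the $\PP_0$-probability that a given ball passes through an $\eta$-singular state under the free flow is $\precsim\eta$.
\item The $\PP_0$-probability that two given balls come within distance $r\le1$ under the free flow is $\precsim r^{d-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set of $\eta$-singular states has measure $\precsim\eta^2$. For the first type of singularity, integrate over $v$ and then over $q$. For the second type, integrate first over a ball which enters only one of the two constraints. If there is no such ball, the constraints are two faces of a box, and the bound is clear.

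Suppose that the state at time $t$ is $\eta$-singular, and let $|t'-t|\le\epsilon\eta$. The functions $f_a$ are Lipschitz in time. The function $|\dot f_a|$ is continuous at collisions with the constraint $a$, and has Lipschitz constant $\precsim1/\epsilon$ as long as no other constraint vanishes. If another constraint vanishes between $t$ and $t'$, then two constraints are small at $t'$. In every case the state at $t'$ is $C\eta$-singular. Summing over a grid of mesh $\epsilon\eta$ proves the first statement.

For the second statement use a grid of mesh $\eta$. For the third use a grid of mesh $r$ and the bound $\PP_0(|q_k-q_l|\le Cr)\precsim r^d$.
\end{proof}

Let $\varphi$ denote the angle of incidence. By Assumption \ref{erg}, if ball $i$ moves freely with speed at least $\kappa$, then almost surely its collisions with scatterers at which $\cos\varphi\ge1/2$ have frequency at least $2\lambda_0$. Here $\lambda_0=\lambda_0(\kappa)\in(0,1)$. Let $\ell_0>0$ bound from below the length of a path between two collisions with scatterers, and let $K_0>0$ bound their principal curvatures from below. Put
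\[
c_0:=\ell_0K_0/2,\qquad\lambda:=\tfrac12\lambda_0\log(1+c_0),\qquad L:=(\log\epsilon)^2,\qquad\eta_\epsilon:=\epsilon^{d+2}.
\]
For small $\kappa'>0$ put $\eta(u):=\kappa'(2+u)^{-2}$. Let $A=A(\kappa,\kappa')$ be a constant, to be fixed in Lemma \ref{plaque}.

From now on $L\le T\le\epsilon^{-d}$. We also fix $\ell+1$ \emph{marked times} in $[-T,-L]$, one of which is $-T$. All estimates are uniform in $T$ and in the marked times. The parameters are chosen in the order $\kappa,\kappa',\delta,\epsilon$, each one small in terms of the previous ones.

\begin{definition}[Good orbits]
Let $\gamma\in[1/2,1]$. A state $x=x(0)$ is $\gamma$-good if the following conditions hold.
\begin{enumerate}[(G1)]
\item $x\in\mathcal X_{\gamma\kappa}$ and $|z|\le2\tau/(\gamma\kappa)$.
\item For $0\le u\le L$, no single ball is in a $\gamma\eta(u)$-singular state at time $-u$.
\item For $0\le u\le L$, ball $i$ has at least $\lambda_0u-1/(\gamma\kappa')$ collisions with scatterers in $[-u,0]$ at which $\cos\varphi\ge\gamma/2$.
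\item For $0\le u\le L$ and $kl\in G$, we have $|q_k(-u)-q_l(-u)|\ge\epsilon+\gamma A\delta e^{-\lambda u}$.
\item For $L-1\le u\le T$, the state $x(-u)$ is not $\gamma\eta_\epsilon$-singular. At the marked times, $f_a\ge\gamma\eta_\epsilon$ for all $a$.
\end{enumerate}
Let $\mathcal G$ be the set of $1$-good states.
\end{definition}

A $\gamma$-good state lies in $\mathcal U$. It has no binary collisions in $[-L,0]$, but may have any number of them before time $-L$.

\begin{lemma}\label{good}
For each $\kappa$ and any choice of $A(\kappa,\kappa')$,
\[
\lim_{\kappa'\to0}\limsup_{\delta\to0}\limsup_{\epsilon\to0}\ \delta^{1-d}\,\PP_\epsilon(\mathcal T_\delta\setminus\mathcal G)=0 .
\]
\end{lemma}
\begin{proof}
Condition (G1) holds on $\mathcal T_\delta$. By Lemma \ref{sing}, condition (G5) fails there with probability $\precsim T\eta_\epsilon/\epsilon\le\epsilon$. By the same lemma, the free orbit brings two balls within distance $2\epsilon$ during $[-L,0]$ with probability $\precsim L\epsilon^{d-1}$. If this does not happen, the true and the free orbits coincide on $[-L,0]$. It is therefore enough to work with the free flow, the measure $\PP_0$ and all $u\ge0$.

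By (\ref{coords}), each one-ball marginal of $\delta^{1-d}\one_{\mathcal T_\delta}\PP_0$ is at most $C(\kappa)$ times the corresponding marginal of $\PP_0$. Conditions (G2) and (G3) concern single balls. Their probability of failure tends to $0$ with $\kappa'$, by Lemma \ref{sing} for (G2) and by the ergodic theorem for (G3).

For (G4) it remains to prove that, with $A$ fixed,
\begin{equation}\label{reencounter}
\PP_0\big(x\in\mathcal T_\delta:\ |q_k(-u)-q_l(-u)|\le2A\delta e^{-\lambda u}\text{ for some }u\ge0,\ k\ne l\big)=o(\delta^{d-1}).
\end{equation}
By Lemma \ref{sing}, the times $u\ge u_0$ contribute $\precsim\delta^{d-1}e^{-\lambda u_0}$. So we may fix $u_0$ and consider only $u\le u_0$.

Use the coordinates (\ref{coords}) with $b=\delta\beta$, $\beta\in\mathbb B_1$. By dominated convergence it suffices to prove the following. For almost all values of the remaining coordinates, the state with $b=0$ has a regular free orbit on $[-u_0,0]$, along which no two balls occupy the same point. Regularity holds because each one-ball marginal is absolutely continuous. The marginal of any pair other than $\{i,j\}$ is also absolutely continuous, so Lemma \ref{sing} excludes coincidences for these pairs.

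The balls $i$ and $j$ are at the same point at time $t_*>0$. Follow their paths backwards from this point, and fix the path of $i$. By (J1), a nonzero Jacobi field which vanishes at the initial point has $\dot J\ne0$ afterwards. Hence the direction of each segment of the path of $j$ is locally a diffeomorphic function of its initial direction. So, for almost every initial direction, no segment of one path is parallel to a segment of the other. The paths then meet for only countably many pairs of positive arc lengths $(y,y')$. The balls themselves meet only if $|v_i|/|v_j|$ is one of the ratios $y/y'$. This has probability zero, and (\ref{reencounter}) follows.
\end{proof}

\subsection{Deformations along a leaf}

In the next two lemmas $x$ is $\frac12$-good, and $J$ is the Jacobi field with $J(-T)=0$ and $J(0)=\hat\zeta$, where $\zeta\perp v_i(0)$ and $|\zeta|=1$. The constants do not depend on $A$.

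\begin{lemma}\label{decay}
$|J(-u)|\precsim e^{-\lambda\min\{u,L\}}$ for $0\le u\le T$.
\end{lemma}
\begin{proof}
Let $Y$ be the Jacobi field of ball $i$ alone on $[-L,0]$ with $Y(-L)=0$ and $Y(0)=\zeta$. By (J2), $Y\perp v_i$ at all times, so $|VY|\ge|Y|$ at collisions. By (J1), $|Y|$ is convex and nondecreasing. At a collision with a scatterer where $\cos\varphi\ge1/4$, its derivative increases by at least $|v_i|K_0|Y|/2$. So $|Y|$ is multiplied by at least $1+c_0$ before the next collision with a scatterer. Now (G3) and convexity give
\[
|Y(-u)|\precsim e^{-2\lambda u},\qquad|\dot Y(-L)|\le|Y(-L+1)|\precsim e^{-2\lambda L}.
\]
Derivatives at $-L$ are taken from the right.

There are no binary collisions in $[-L,0]$. Hence $Z:=J-\hat Y$ is a Jacobi field of the gas on this interval, with $Z(0)=0$ and $Z(-L)=J(-L)$. By convexity of $|Z|$ and of $|J|$, at time $-L$ we have
\[
\langle Z,\dot Z\rangle\le-|J(-L)|^2/L,\qquad\langle J,\dot J\rangle\ge0 .
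\]
Subtracting, we get $|J(-L)|^2/L\le|J(-L)|\,|\dot Y(-L)|$. Thus $|J(-L)|\precsim Le^{-2\lambda L}\precsim e^{-\lambda L}$. By convexity again, $|J(-L)|$ bounds $|Z|$ on $[-L,0]$ and $|J|$ on $[-T,-L]$. The lemma follows.
\end{proof}

Put $\theta(u):=\eta(u+1)$ for $u<L-1$, and $\theta(u):=\eta_\epsilon$ for $u\ge L-1$. This function is nonincreasing. Define
\[
E_p(u):=\theta(u)^{-p}e^{-\lambda\min\{u,L\}} .
\]
Below, $p$ is an absolute constant which may increase from line to line. A prime denotes the derivative along the leaf in the direction given by $J$.

\begin{lemma}\label{distortion}
We have $|\dot J(-u)|\precsim E_p(u)$. The time, the point and the velocities of the $m$-th collision have derivatives $\precsim E_p(|t_m|)$. Moreover,
\[
\|B(0)'\|+|(\log D)'|\precsim1 .
\]
\end{lemma}
\begin{proof}
Consider a window $[-u-1,-u]\cap[-T,0]$, and write $\theta=\theta(u)$. If $u\ge L-1$, then by (G5) successive collisions in the window are separated by a time at least $c\theta$. If $u<L-1$, the same is true for each ball, by (G2) and (G4). So the window contains $\precsim\theta^{-1}$ collisions.

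At each of them $|v\cdot\nu|\ge c\theta$. The curvature $K$ and its derivative are $\precsim\theta^{-1}$, because binary collisions occur only where $\theta=\epsilon^{d+2}$. Hence $\|\mathcal K_m\|\precsim\theta^{-2}$. Also $\Delta_0\ge c\eta_\epsilon$, since $-T$ is marked. From (\ref{Bbound}) we get $\|B(-u)\|\precsim\theta(u)^{-3}$ whenever $-u\ge t_1$.

Since $\dot J=BJ$, and $\dot J$ is constant before $t_1$, Lemma \ref{decay} gives the bound on $\dot J$. The derivative of a collision time is $-J^-\cdot\nu/(v\cdot\nu)$, and the derivative of a collision point is $VJ^-$. This proves the second statement. It also gives $\|R_m'\|+\|\mathcal K_m'\|\precsim E_p(|t_m|)$.

Differentiating (\ref{riccati}) and using $\|(I+\Delta_mB_m^+)^{-1}\|\le1$, we obtain
\begin{align*}
\|(B_m^+)'\|&\le\|(B_m^-)'\|+2\|R_m'\|\big(\|B_m^-\|+\|\mathcal K_m\|\big)+\|\mathcal K_m'\|,\\
\|(B_{m+1}^-)'\|&\le\|(B_m^+)'\|+|\Delta_m'|\,\|B_{m+1}^-\|^2,\\
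\big|\big(\log\det(I+\Delta_mB_m^+)\big)'\big|&\le dN\big(\Delta_m\|(B_m^+)'\|+|\Delta_m'|\,\|B_{m+1}^-\|\big).
\end{align*}
The errors are added and never multiplied. Therefore $\|(B_m^\pm)'\|\precsim\sum_{m'\le m}E_p(|t_{m'}|)$, and
\[
\|B(0)'\|+|(\log D)'|\precsim\sum_m(1+|t_m|)\,E_p(|t_m|).
\]
The collisions with $|t_m|<L-1$ contribute $\precsim1$, because there $\theta^{-1}$ is a polynomial in $u$. The others contribute $\precsim T^2\eta_\epsilon^{-p-1}e^{-\lambda(L-1)}$. This tends to $0$, since $e^{-\lambda L}$ is smaller than any power of $\epsilon$.
\end{proof}

Let $\Psi$ be a fixed Lipschitz function of the states at the marked times.

\begin{lemma}[Plaques]\label{plaque}
For a suitable $A(\kappa,\kappa')$, every $x\in\mathcal T_\delta\cap\mathcal G$ lies in an open subset $P$ of its leaf $\Pi^{-1}(c)$ with the following properties.
\begin{enumerate}
\item The map $b:P\to\mathbb B_\delta$ is a diffeomorphism, and all points of $P$ are $\frac12$-good.
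\item The diameter of $P$ and the oscillation of $\Psi$ on $P$ are $\precsim\delta$.
\item The image of $\mu_c|_P$ under $b$ has a density $g_P$ such that the oscillation of $\log g_P$ is $\precsim\delta$.
\end{enumerate}
Any two such sets $P$, which we call plaques, are equal or disjoint.
\end{lemma}
\begin{proof}
A $\frac12$-good state has no collisions in $[-\kappa^2/10,0]$, by (G1) and (G4). So $\|B(0)\|\le10\kappa^{-2}$ by (\ref{Bbound}). By Lemma \ref{leaves} and (\ref{transv}), the restriction of $b$ to the leaf is a local diffeomorphism at such a state, and the derivative of its inverse is $\precsim1$.

Let $\beta\in\mathbb B_\delta$. Lift the segment from $b(x)$ to $\beta$ to a path in the leaf starting at $x$, for as long as the path stays $\frac12$-good. Its length is $\precsim\delta$. We claim that it consists of $\frac34$-good states.

Condition (G1) is clear. By Lemma \ref{decay}, the positions at time $-u$ move by at most $C_1\delta e^{-\lambda\min\{u,L\}}$, where $C_1$ does not depend on $A$. Taking $A:=8C_1$ gives (G4). By Lemma \ref{distortion}, the collision times and velocities move by $\precsim\delta\sup E_p\precsim\delta$, and so do the angles of incidence which are at most $\pi/3$. This gives (G3).

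For (G2) and (G5), fix $u$, and let $\eta$ be the relevant margin, $\eta(u)$ or $\eta_\epsilon$. For every fixed $p$, the quantity $\delta E_p(u)/\eta$ is uniformly small. So at time $-u$ all the $f_a$ change by less than $\eta/4$ along the path. This settles the marked times and the singularities of the second type.

Suppose that $f_a\le3\eta/4$ somewhere on the path. Then $f_a\le\eta$ at $x$, so the other relevant constraints exceed $\eta$ at $x$, and they do not vanish at time $-u$ anywhere on the path. Hence $|\dot f_a|$ is continuous along the path. By Lemmas \ref{decay} and \ref{distortion} it changes by $\precsim\delta E_p(u)$, which is less than $\eta/4$. At $x$ it exceeds $\eta$. This excludes singularities of the first type and proves the claim.

The collision data are Lipschitz along the path. So at a limit point the orbit is regular, and all nearby points of the leaf are $\frac12$-good. Hence the whole segment lifts. The endpoint of the lift depends smoothly on $\beta$, and defines a section of $b$ over $\mathbb B_\delta$. Let $P$ be its image. Then $P$ is connected, open in the leaf, and closed in the part of the leaf where $|b|<\delta$. So it is a connected component of that part. This proves the first and the last statements.

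No collision crosses a marked time along the lifts. The second statement therefore follows from the bounds on $J$ and $\dot J$.

By Lemma \ref{leaves}, $1/g_P$ is proportional to the product of $|v_i(0)|$, $D$ and the Jacobian of $b$ along the leaf. By (\ref{transv}), the logarithm of this Jacobian is a Lipschitz function of $(x,B(0))$. So the third statement follows from Lemma \ref{distortion}.
\end{proof}

\section{Molecular Chaos and the Markov Limit}\label{proofs}

\subsection{Collisions and near misses}

Let $h$ be continuous and $\psi$ Lipschitz, both with values in $[0,1]$. Choose a continuous $\chi\ge0$ supported in $[\tau/3,2\tau/3]$ with $\int\chi=1$. Choose a continuous $\omega$ with $\one_{\mathcal X_{2\kappa}}\le\omega\le\one_{\mathcal X_\kappa}$. For $\beta\in\mathbb B_1$ put
\[
n(w,\beta):=O(w)\beta+\sqrt{1-|\beta|^2}\,w/|w|,\qquad\Xi(x,\beta):=\omega(x)\chi(t_*)\,h\big(v,n(w,\beta)\big).
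\]
In a collision with impact parameter $b=\epsilon\beta$, the vector $n$ equals $n(w,\beta)$. Also $(w\cdot n)\,dn=|w|\,d\beta$. For small $r>0$ define
\[
F_r(x):=r^{1-d}\,\Xi(x,b/r)\ \text{ on }\mathcal T_r,\qquad F_r:=0\ \text{ elsewhere}.
\]
The function $F_\epsilon$ detects collisions, while $F_\delta$ detects near misses.

\begin{lemma}\label{compare}
For each $\kappa$,
\[
\liminf_{\delta\to0}\liminf_{\epsilon\to0}\ \inf\big(\EE_\epsilon[\Psi F_\epsilon]-\EE_\epsilon[\Psi F_\delta]\big)\ge0,
\]
where the infimum is over $T\in[L,\epsilon^{-d}]$ and the marked times.
\end{lemma}
\begin{proof}
Let $P$ be a plaque, and let $x_y$ be its point with $b=y$. By Lemma \ref{plaque} and the uniform continuity of $\Xi$, for every $r\le\delta$ we have
\begin{align*}
\int_P\Psi F_r\,d\mu_c&=\int_{\mathbb B_1}\Psi(x_{r\beta})\,\Xi(x_{r\beta},\beta)\,g_P(r\beta)\,d\beta\\
&=g_P(0)\Big(\Psi(x_0)\int_{\mathbb B_1}\Xi(x_0,\beta)\,d\beta+o(1)\Big).
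\end{align*}
Here $o(1)\to0$ as $\delta\to0$, uniformly in $P$, $r$ and small $\epsilon$. The main term does not depend on $r$, and $g_P(0)\precsim\delta^{1-d}\mu_c(P)$. Therefore
\[
\int_P\Psi F_\epsilon\,d\mu_c\ge\int_P\Psi F_\delta\,d\mu_c-o(1)\,\delta^{1-d}\mu_c(P).
\]

The plaques are disjoint and cover $\mathcal T_\delta\cap\mathcal G$. They lie in the set where $x\in\mathcal X_{\kappa/2}$, $|z|\le\kappa$ and $|b|<\delta$, which has measure $\precsim\delta^{d-1}$. Sum over the plaques in one leaf, use $\Psi F_\epsilon\ge0$ on the rest of the leaf, and integrate over $c$. This gives
\[
\EE_\epsilon[\Psi F_\epsilon]\ge\EE_\epsilon[\Psi F_\delta]-\|\chi\|_\infty\,\delta^{1-d}\PP_\epsilon(\mathcal T_\delta\setminus\mathcal G)-o(1).
\]
Neither expectation depends on $\kappa'$, so Lemma \ref{good} completes the proof.
\end{proof}

Let $\bar F_\delta(s)$ be the conditional expectation of $F_\delta$ under $\PP_0$, given the speeds $s$. We regard it also as a function of the state.

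\begin{lemma}\label{average}
For fixed $\kappa,\delta$ and $t'<t''$, put $I_\epsilon:=\epsilon^{1-d}[t',t'']$. Then
\[
\lim_{\epsilon\to0}\EE_\epsilon\Big|\epsilon^{d-1}\int_{I_\epsilon}(F_\delta-\bar F_\delta)(x(t))\,dt\Big|=0 .
\]
Moreover, $\lim_{\kappa\to0}\limsup_{\delta\to0}\EE_0|\bar F_\delta-\bar h_{ij}|=0$.
\end{lemma}
\begin{proof}
For fixed speeds, the free flow is a product of ergodic flows run at speeds $s_k$. It is ergodic unless $\sum s_k\xi_k=0$ for some eigenfrequencies $\xi_k$ of the factors, not all zero. These relations define countably many hyperplanes. So the free flow is ergodic for almost every $s$, and the average of $F_\delta-\bar F_\delta$ over $[0,S]$ along it tends to $0$ in $L^1(\PP_0)$ as $S\to\infty$.

Fix $S$. By Lemma \ref{sing}, the true and the free orbits agree on $[0,S]$ with probability tending to $1$. Divide $I_\epsilon$ into intervals of length $S$, and use the invariance of $\PP_\epsilon$ and the boundedness of $F_\delta$. Letting $\epsilon\to0$ and then $S\to\infty$ proves the first statement.

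For the second, integrate over $q_j$ in the coordinates (\ref{coords}). On the support of $F_\delta$ we have $|z|<\kappa$, and so $q_i\in Q_i\cap Q_j$. Thus $\bar F_\delta$ is given by the integral defining $\bar h_{ij}$, with an extra factor $\omega\le1$ averaged over the positions. This factor equals $1$ if the state with $q_j$ replaced by $q_i$ lies in $\mathcal X_{3\kappa}$. As $\kappa\to0$, this condition exhausts a set of full measure. Dominated convergence finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{chaos}}

By linearity we may assume that $h$ and $\psi$ take values in $[0,1]$. Put
\[
X_\epsilon:=H_\epsilon-\int_{t'}^{t''}\bar h_{ij}(s^\epsilon(t))\,dt .
\]
The mean of the sum of $h$ over the collisions of $i$ and $j$ in unit time is the flux of $h\,\PP_\epsilon$ through the corresponding part of the boundary. This flux equals
\begin{equation}\label{flux}
\epsilon^{d-1}\big(\EE_0\bar h_{ij}+o(1)\big).
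\end{equation}
The law of $s^\epsilon(t)$ does not depend on $t$ or $\epsilon$. Hence $\EE_\epsilon X_\epsilon\to0$.

Suppose that $F_\epsilon(x(t))>0$. By the definition of $\mathcal X_\kappa$ and since $\tau\le\kappa^2/100$, the next collision of the gas is between $i$ and $j$. It takes place before time $t+\tau$, and has $n=n(w,b/\epsilon)$. Until then $v$ and $b$ are constant, and $t_*$ decreases at unit rate. Since $\int\chi=1$ and $\omega\le1$, this collision contributes at most $h(v,n)$ to $\epsilon^{d-1}\int F_\epsilon(x(t))\,dt$.

Let $I_\epsilon':=[\epsilon^{1-d}t'+L,\ \epsilon^{1-d}t''-\tau]$. We have shown that
\[
H_\epsilon\ge\epsilon^{d-1}\int_{I_\epsilon'}F_\epsilon(x(t))\,dt .
\]
For $t\in I'_\epsilon$, shift time by $t$ and apply Lemma \ref{compare} with $T=t$ and marked times $\epsilon^{1-d}r_m-t$. Then apply Lemma \ref{average}, noting that $\epsilon^{d-1}L\to0$. Letting $\epsilon\to0$, then $\delta\to0$, and then $\kappa\to0$, we obtain
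\[
\liminf_{\epsilon\to0}\EE_\epsilon[\Psi X_\epsilon]\ge0 .
\]
The same inequality holds with $1-\Psi$ in place of $\Psi$. The sum of the two expectations is $\EE_\epsilon X_\epsilon$, which tends to $0$. So $\EE_\epsilon[\Psi X_\epsilon]\to0$. \qed

\subsection{Conclusion of the proof of Theorem \ref{main}}

By approximation in $L^1(\PP_0)$ we may assume that $\varrho$ is bounded and Lipschitz.

\emph{Finite-dimensional distributions.} Let $0=r_0\le\dots\le r_\ell$, and put
\[
\Psi:=\varrho(x(0))\prod_{m=0}^\ell\phi_m(s^\epsilon(r_m)),
\]
where the $\phi_m\ge0$ are bounded and Lipschitz. For $t\ge r_\ell$ define measures by $\pi^\epsilon_t(\phi):=\EE_\epsilon[\Psi\,\phi(s^\epsilon(t))]$. They are dominated by a fixed multiple of the equilibrium law of the speeds. By (\ref{flux}) they are uniformly Lipschitz in $t$ for the total variation norm. So every sequence $\epsilon\to0$ has a subsequence along which $\pi_t^\epsilon\to\pi_t$ weakly for all $t$.

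Let $\phi$ be bounded and continuous. The increment of $\phi(s^\epsilon(t))$ is the sum of $h=\phi(s')-\phi(s)$ over the binary collisions. Applying Theorem \ref{chaos} to each edge gives
\[
\pi_{t''}(\phi)-\pi_{t'}(\phi)=\int_{t'}^{t''}\pi_t(\mathcal L\phi)\,dt,\qquad r_\ell\le t'<t''.
\]
The operator $\mathcal L$ preserves the space of continuous functions supported in a given ball $\{|s|\le S\}$, and is bounded on it. So this equation has the unique solution $\pi_t=\pi_{r_\ell}e^{(t-r_\ell)\mathcal L}$. By induction on $\ell$, the finite-dimensional distributions of $s^\epsilon$ converge to those of $s$.

\emph{Paths.} Take first $\varrho=1$, so that the limit is stationary. Fix $\bar t>0$ and divide $[0,\bar t]$ into $n$ equal intervals. Choose $\iota_n\in(0,1/n)$ such that, almost surely, no increment of $s$ over one of these intervals has norm exactly $\iota_n$. Let $M_n^\epsilon$ be the number of intervals over which the increment of $s^\epsilon$ has norm greater than $\iota_n$. Define $M_n$ in the same way for $s$.

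Then $M_n^\epsilon\le\mathcal N^\epsilon(\bar t)$, and $\EE_\epsilon M_n^\epsilon\to\EE M_n$ as $\epsilon\to0$. Almost surely every jump changes $s$, so $\EE M_n\to\EE\mathcal N(\bar t)$ as $n\to\infty$. By (\ref{flux}), $\EE_\epsilon\mathcal N^\epsilon(\bar t)\to\EE\mathcal N(\bar t)$. Consequently
\[
\lim_{n\to\infty}\limsup_{\epsilon\to0}\PP_\epsilon\big(\mathcal N^\epsilon(\bar t)\ne M_n^\epsilon\big)=0 .
\]
By domination the same holds for every bounded $\varrho$.

If $\mathcal N^\epsilon(\bar t)=M_n^\epsilon$, then each interval contains at most one binary collision, and contains one exactly when its increment exceeds $\iota_n$. By (\ref{flux}), the last interval contains none with probability $1-O(1/n)$. On this event $(s^\epsilon,\mathcal N^\epsilon)$ lies within Skorokhod distance $\bar t/n$ of a step path determined by the values of $s^\epsilon$ at the division points. The same is true for $(s,\mathcal N)$. For fixed $n$ these step paths converge in law, by the first part of the proof and the choice of $\iota_n$. Letting $n\to\infty$ proves the theorem. \qed

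\section{Applications}\label{apps}

The measure $\sigma^N$ is invariant under rotations. So in (\ref{gen}) one may fix the vector $n$, and replace the integral over $n$ by the area of the sphere. Up to a constant factor on each edge, the result is the generator proposed by Gaspard and Gilbert \cite{GG1,GG2}.

\subsection{A gas of hard spheres in a container}

Let $G$ be the complete graph, and let all the $Q_k$ be equal to $Q$. This is the usual gas of hard balls, with $Q$ the region available to the centres. The limit is Kac's hard sphere process, with the directions of the velocities resampled between collisions. In dimension three it takes a simple form.

\begin{corollary}\label{gas}
Let $Q$ be a three-dimensional box with at least one spherical scatterer. Consider $N$ hard spheres of diameter $\epsilon$ with centres in $Q$, and an absolutely continuous initial law as in Theorem \ref{main}. On the time scale $\epsilon^{-2}$, the energies $E_k=|v_k|^2/2$ converge to the jump process in which each pair $(E_k,E_l)$ jumps to $(E_k+\xi,E_l-\xi)$ at the rate
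\[
\frac{\sqrt2\,\pi}{|Q|}\,\sqrt{\frac{\min\{E_k,\,E_l,\,E_k+\xi,\,E_l-\xi\}}{E_kE_l}}\ d\xi,\qquad-E_k<\xi<E_l .
\]
\end{corollary}
\begin{proof}
Assumption \ref{erg} holds, so we only have to compute (\ref{gen}). For fixed $n$, the components $v_k\cdot n$ and $v_l\cdot n$ are uniform on $[-s_k,s_k]$ and $[-s_l,s_l]$. Let $y,y'$ be their absolute values. Then $\xi=(y'^2-y^2)/2$. The sum of $((v_k-v_l)\cdot n)_+$ over the four choices of signs is $2\max\{y,y'\}$.

If $\xi>0$, then $d\xi=y'\,dy'$, and $y$ ranges over $[0,\min\{s_k,s_l'\}]$. So the rate has density
\[
\frac{4\pi}{|Q|}\cdot\frac{2\min\{s_k,s_l'\}}{4s_ks_l}.
\]
Since $s_k=\sqrt{2E_k}$, this is the stated formula. The case $\xi<0$ is symmetric.
\end{proof}

\subsection{A heat conducting chain}

Consider $N$ balls of diameter one in a stack of parallel planes at mutual distance $\sqrt{1-\epsilon^2}$. The centre of the $k$-th ball slides without friction in the $k$-th plane, inside a planar table $Q_k$. Only neighbours can touch, and they do so exactly when their horizontal distance is $\epsilon$. The impulses which keep the centres in the planes are vertical, so the horizontal velocities change according to (\ref{rule}). Thus this mechanical system is the gas of section \ref{defs}, with $d=2$ and $G$ a path. Assumption \ref{erg} holds automatically.

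\begin{corollary}\label{chain}
For any $N$, any planar tables and any initial law as in Theorem \ref{main}, the energies of this chain converge on the time scale $\epsilon^{-1}$ to the nearest neighbour energy exchange process with generator (\ref{gen}).
\end{corollary}

This carries out the first step of the programme of \cite{GG1} for this chain. Other lattices are obtained by letting the $Q_k$ be overlapping cells.

\begin{remark}
Our results have the following limits. The proof gives no rate of convergence and no uniformity in $N$, and we do not address the hydrodynamic limit. In the original geometry of \cite{BLPS,GG1} the balls are large, and they meet only when both are near corners of their cells; this case is not covered. Neither are focusing tables such as the stadium, for which the convexity (J1) fails.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AMM} J.~F. Alves, J.~S. Matias and I.~Melbourne. Martingale methods for maximal large deviations and Young towers. arXiv:2605.05968, 2026.

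\bibitem{BCST} P.~B\'alint, N.~Chernov, D.~Sz\'asz and I.~P. T\'oth. Multi-dimensional semi-dispersing billiards: singularities and the fundamental theorem. \emph{Ann. Henri Poincar\'e}, 3:451--482, 2002.

\bibitem{BGNST} P.~B\'alint, T.~Gilbert, P.~N\'andori, D.~Sz\'asz and I.~P. T\'oth. On the limiting Markov process of energy exchanges in a rarely interacting ball-piston gas. \emph{J. Stat. Phys.}, 166:903--925, 2017.

\bibitem{BNST} P.~B\'alint, P.~N\'andori, D.~Sz\'asz and I.~P. T\'oth. Equidistribution for standard pairs in planar dispersing billiard flows. \emph{Ann. Henri Poincar\'e}, 19:979--1042, 2018.

\bibitem{BLPS} L.~Bunimovich, C.~Liverani, A.~Pellegrinotti and Y.~Suhov. Ergodic systems of $n$ balls in a billiard table. \emph{Comm. Math. Phys.}, 146:357--396, 1992.

\bibitem{BS1} L.~Bunimovich and Y.~Su. Back to boundaries in billiards. arXiv:2203.00785, 2022.

\bibitem{BS2} L.~Bunimovich and Y.~Su. Maximal large deviations and slow recurrences in weakly chaotic systems. arXiv:2208.03603, 2022.

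\bibitem{BS3} L.~Bunimovich and Y.~Su. Statistical properties for irregular observables in slowly mixing hyperbolic systems. arXiv:2608.15569, 2026.

\bibitem{BFK} D.~Burago, S.~Ferleger and A.~Kononenko. Uniform estimates on the number of collisions in semi-dispersing billiards. \emph{Ann. of Math. (2)}, 147:695--708, 1998.

\bibitem{CD} N.~Chernov and D.~Dolgopyat. Brownian Brownian motion I. \emph{Mem. Amer. Math. Soc.}, 198(927), 2009.

\bibitem{CFS} I.~P. Cornfeld, S.~V. Fomin and Ya.~G. Sinai. \emph{Ergodic Theory}. Springer, 1982.

\bibitem{DHM} Y.~Deng, Z.~Hani and X.~Ma. Long time derivation of the Boltzmann equation from hard sphere dynamics. arXiv:2408.07818, 2024.

\bibitem{DL} D.~Dolgopyat and C.~Liverani. Energy transfer in a fast-slow Hamiltonian system. \emph{Comm. Math. Phys.}, 308:201--225, 2011.

\bibitem{DN} D.~Dolgopyat and P.~N\'andori. The first encounter of two billiard particles of small radius. arXiv:1603.07590, 2016.

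\bibitem{DR} R.~Durrett and S.~I. Resnick. Functional limit theorems for dependent variables. \emph{Ann. Probab.}, 6:829--846, 1978.

\bibitem{GG1} P.~Gaspard and T.~Gilbert. Heat conduction and Fourier's law by consecutive local mixing and thermalization. \emph{Phys. Rev. Lett.}, 101:020601, 2008.

\bibitem{GG2} P.~Gaspard and T.~Gilbert. Heat transport in stochastic energy exchange models of locally confined hard spheres. \emph{J. Stat. Mech.}, P08020, 2009.

\bibitem{GKS} A.~Grigo, K.~Khanin and D.~Sz\'asz. Mixing rates of particle systems with energy exchange. \emph{Nonlinearity}, 25:2349--2376, 2012.

\bibitem{Kac} M.~Kac. Foundations of kinetic theory. In \emph{Proc. Third Berkeley Symp. Math. Statist. Probab.}, vol.~3, pages 171--197, 1956.

\bibitem{Lanford} O.~E. Lanford. Time evolution of large classical systems. In \emph{Dynamical Systems, Theory and Applications}, Lecture Notes in Physics 38, pages 1--111. Springer, 1975.

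\bibitem{Sasada} M.~Sasada. Spectral gap for stochastic energy exchange model with nonuniformly positive rate function. \emph{Ann. Probab.}, 43:1663--1711, 2015.

\bibitem{Sinai} Ya.~G. Sinai. Dynamical systems with elastic reflections. \emph{Russian Math. Surveys}, 25(2):137--189, 1970.

\bibitem{SC} Ya.~G. Sinai and N.~I. Chernov. Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls. \emph{Russian Math. Surveys}, 42(3):181--207, 1987.

\end{thebibliography}
\end{document}
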